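\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\KK}{\mathbb K}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\eps}{\epsilon}
\newcommand{\tens}{\otimes}
\title[Spherical functions of affine type]{Spherical functions of affine quantum symmetric pairs}
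\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every affine Satake diagram, we show that the quantum zonal spherical
functions are the Macdonald--Koornwinder functions of the restricted affine
root system, up to a power series in the nome.
At the critical level they become eigenfunctions of the elliptic difference
operators of Ruijsenaars and van Diejen and of their analogues for the other
root systems.
For the $q$-Onsager algebra this establishes the link with van Diejen's model
that Kolb predicted.
\end{abstract}
\maketitle

\section{Introduction}

In finite type, the zonal spherical functions of a quantum symmetric pair are
Macdonald--Koornwinder polynomials. After the classical families treated in
\cite{Koo93,Nou96,NDS97}, Letzter proved this for standard pairs whose
restricted root system is reduced \cite{Let04}. Schl\"osser extended the
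result to all types except FII \cite{Sch26}, and Han settled FII \cite{Han26}.

Kolb constructed quantum symmetric pairs for Kac--Moody algebras \cite{Kol14}.
In \cite{Kol15} he computed the radial part of the undeformed Casimir element
for the Onsager algebra. The introduction of that paper proposes an affine
version of Letzter's theory, and predicts that the $q$-Onsager algebra leads
to van Diejen's elliptic model \cite{vD94}. To our knowledge both problems
have remained open. Radial parts for a class of pairs are studied in
\cite{Ald15}, and the identifications of \cite{MS26} are confined to finite
type.

We solve both problems, for all affine Satake diagrams. From the restricted
roots and the rank-one Askey--Wilson parameters alone we define an algebra of
affine Macdonald--Koornwinder operators. We determine its structure and prove
that its joint eigenfunctions are exactly the spherical functions
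(Theorem~\ref{thm:main}). The normalized spherical functions are regular at
the critical level. There the radial part of the quantum Casimir operator
commutes with the elliptic Hamiltonians, and the spherical functions
diagonalize them (Theorem~\ref{thm:critical}).

The closest earlier results concern traces of intertwiners in type $A$. These
give the affine Macdonald polynomials of Etingof and Kirillov \cite{EK95} and
the affine Macdonald operators of \cite{Eti95}. Shiraishi's conjectures
\cite{Shi19} suggest our normalization at the critical level, and the radial
Casimir operator is an analogue of the operator $\mathcal T$ of \cite{LNS20}.
Defining an algebra of difference operators by one condition for each simple
root follows \cite{GKV97,Rai20}. The elliptic operators are due to Ruijsenaars
\cite{Rui87}, van Diejen \cite{vD94}, and Komori and Hikami \cite{KH97,Kom99}.

The finite-type proofs recover a radial operator of small order from its
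leading term. Here the radial Casimir operator has infinite order, so we
divide it by its counterpart for a rank-one Levi subalgebra. Each homogeneous
piece of the quotient has finite order and acts by a band matrix on
Askey--Wilson polynomials. We show that such an operator belongs to the
Askey--Wilson algebra. If an operator has this property at every node, then
its leading exponent is a multiple of the null root, and both theorems follow
from this rigidity. The only input on spherical functions is the rank-one
identification, which Han's theorem completes.

All functions below are formal series. We do not compute the normalizing
series in the nome, and we do not compare our functions with those of
\cite{EK95,Shi19}. The rigidity argument does not extend to indefinite type.

Section~\ref{sec:conventions} contains the definitions and the two theorems.
In Section~\ref{sec:radial} we construct spherical functions and radial parts.
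Section~\ref{sec:rankone} characterizes the Askey--Wilson algebra, and
Section~\ref{sec:local} applies the characterization to the Casimir operator.
Section~\ref{sec:operators} proves Theorem~\ref{thm:main}.
Section~\ref{sec:critical} proves Theorem~\ref{thm:critical} and ends with
examples.

\section{Conventions and main results}\label{sec:conventions}

Write $\NN=\ZZ_{\ge0}$. Let $\KK$ be the field of series $\sum c_rq^r$ with
complex coefficients and real exponents tending to $-\infty$. It is
algebraically closed, complete for $|q^r|=\exp(r)$, and contains
$\overline{\mathbb C(q)}$.

Let $\mathfrak g$ be an affine Kac--Moody algebra. Its simple roots
$\alpha_j$ $(j\in I)$ lie in the real weight space $\mathfrak h$, which has a
nondegenerate invariant form with $(\alpha_j,\alpha_j)\in2\ZZ_{>0}$. Let $U$ be
the quantum group over $\KK$ with generators $E_j,F_j$ and $K_\nu$, where $\nu$
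runs over the real span of the roots. Put $K_j=K_{\alpha_j}$ and
$q_j=q^{(\alpha_j,\alpha_j)/2}$. As in \cite{Han26}, we use the braid operators
$T_w=T''_{w,1}$, the coproduct
\[
\Delta(E_j)=E_j\tens1+K_j\tens E_j,\qquad
\Delta(F_j)=F_j\tens K_j^{-1}+1\tens F_j,
\]
and the antiautomorphism $\varrho$ with $\varrho(E_j)=q_j^{-1}F_jK_j$,
$\varrho(F_j)=q_jK_j^{-1}E_j$ and $\varrho(K_\nu)=K_\nu$. Modules are
$\mathfrak h$-graded, with finite-dimensional weight spaces and weights bounded
above, and $K_\nu$ acts on weight $\mu$ by $q^{(\nu,\mu)}$. The simple module
of highest weight $\lambda$ is $V(\lambda)$. For $J\subset I$, the subalgebra
$U_J$ is generated by $E_j,F_j$ $(j\in J)$ and all $K_\nu$.

Fix an admissible pair $(X,\tau)$ \cite[Definition~2.3]{Kol14}. Extend $\tau$
to $\mathfrak h$ so that it fixes a Weyl vector $\rho_{\mathfrak g}$, and put
\[
\Theta=-w_X\tau,\quad \fa=\ker(\Theta+1),\quad
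\tilde\mu=\tfrac12(\mu-\Theta\mu),\quad \rho=\tilde\rho_{\mathfrak g}.
\]
Let $\bar I$ represent the $\tau$-orbits in $I\setminus X$. We assume
$|\bar I|\ge2$, since otherwise every restricted root is null and there is
nothing to identify. Each $J_i=X\cup\{i,\tau i\}$ then has finite type. Put
\[
I_{\rm ns}=\{j:\Theta\alpha_j=-\alpha_j\},\quad
\mathcal S=\{j\in I_{\rm ns}:\langle\alpha_j,\alpha_k^\vee\rangle\in2\ZZ
\text{ for all }k\in I_{\rm ns}\}.
\]
Let $U_\bullet$ be generated by $E_j,F_j$ $(j\in X)$ and the $K_\nu$ with
$\Theta\nu=\nu$. The coideal subalgebra $B$ is generated by $U_\bullet$ and
\[
B_j=F_j+c_jT_{w_X}(E_{\tau j})K_j^{-1}+s_jK_j^{-1}\qquad(j\notin X).
\]
A second coideal $B'$ has parameters $c'_j,s'_j$. On each $J_i$, both sets of
parameters are normalized as in \cite[Definition~2.4]{Sch26}. We require
$s_j=s'_j=0$ for $j\notin\mathcal S$ and $c_j=q_j^{-1}$ for $j\in I_{\rm ns}$.
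We fix the remaining signs by taking $c'_j=c_j$ whenever $\tau j=j$ or
$(\alpha_j,\Theta\alpha_j)=0$. By \cite[Proposition~4.6]{BW18}, applied to each
$J_i$, we have $\varrho(B)=B$. Using only $j\in J_i$ defines
$B_{J_i},B'_{J_i}\subset U_{J_i}$.

A \emph{spherical pair} in a module $M$ consists of a linear form $f$ on $M$
and a vector $v\in\prod_\mu M_\mu$ with $fb'=\eps(b')f$ $(b'\in B')$ and
$bv=\eps(b)v$ $(b\in B)$. The form $f$ vanishes on weights outside $\fa$. The
\emph{spherical function} of the pair is the shifted restriction
\[
\phi_{f,v}=\sum_{\mu\in\fa}q^{-(\rho,\mu)}f(v_\mu)e^\mu .
\]

For $i\in\bar I$ and $\mu\in\fa$, set
\[
\xi_i=\begin{cases}2\tilde\alpha_i&(\alpha_i,\Theta\alpha_i)>0,\\
\tilde\alpha_i&\text{otherwise},\end{cases}\qquad
\beta_i=\begin{cases}\alpha_i&i\in\mathcal S,\\
2\tilde\alpha_i&\text{otherwise},\end{cases}\qquad
n_i(\mu)=\frac{(\mu,\xi_i)}{(\xi_i,\xi_i)}.
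\]
Call $i$ \emph{ordinary} if $\beta_i=2\xi_i$; otherwise $\beta_i=\xi_i$. Since
$\langle\Theta\alpha_i,\alpha_i^\vee\rangle\in\{-2,0,1\}$, the number $n_i(\mu)$
equals $\frac12\langle\mu,\alpha_i^\vee\rangle$ for $i\in I_{\rm ns}$ and
$\langle\mu,\alpha_i^\vee\rangle$ for the other $i$. Hence
$n_i(\beta_j)\in\ZZ$. Also $(\beta_i,\beta_j)\le0$ for $i\ne j$, and the null
root of $\mathfrak g$ is a positive combination of the $\beta_i$. So the
$\beta_i$ are the simple roots of an affine root system in $\fa$. Let $W$ be its
Weyl group, with simple reflections $\sigma_i$. Put
\[
\Gamma=\bigoplus_i\ZZ\beta_i,\quad \Gamma^+=\bigoplus_i\NN\beta_i,\quad
\Lambda=\{\mu\in\fa:n_i(\mu)\in\ZZ\text{ for all }i\},
\]
and let $\Lambda^+$ be the dominant part of $\Lambda$. Let $\delta\in\Gamma^+$
be the primitive null vector, and $p=e^{-\delta}$ the nome. We order $\fa$ by
$\Gamma^+$. A set is \emph{bounded above} if finitely many sets
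$\mu-\Gamma^+$ cover it. A weight $\lambda\in\fa$ is \emph{generic} if $1$ and
the numbers $(\lambda,\beta_i)$ are linearly independent over $\mathbb Q$.

Define operators
\[
T_\eta e^\mu=q^{(\eta,\mu)}e^\mu,\qquad Y^\eta=q^{(\rho,\eta)}T_\eta\qquad
(\eta,\mu\in\fa),
\]
and put $z_i=e^{\xi_i}$, $y_i=Y^{\xi_i}$, $Q_i=q^{(\xi_i,\xi_i)}$ and
$\kappa_i=q^{(\rho,\xi_i)}$. Given $a_{i1},\dots,a_{i4}\in\KK$ with product
$Q_i\kappa_i^2$, the Askey--Wilson operator is
\begin{equation}\label{eq:AW}
\begin{gathered}
L_i=\kappa_i^{-1}\bigl(A_i(z_i)(T_{\xi_i}-1)+A_i(z_i^{-1})(T_{-\xi_i}-1)\bigr)
+\kappa_i+\kappa_i^{-1},\\
A_i(z)=\frac{\prod_{r=1}^4(1-a_{ir}z)}{(1-z^2)(1-Q_iz^2)}.
\end{gathered}
\end{equation}
Its monic symmetric eigenpolynomials $P_{i,n}(z_i)$ have the distinct
eigenvalues $\kappa_iQ_i^n+\kappa_i^{-1}Q_i^{-n}$, and they satisfy a
three-term recurrence \cite{AW85}. For $\lambda\in\fa$ with
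$n=n_i(\lambda)\in\NN$, put $P^i_\lambda=e^{\lambda-n\xi_i}P_{i,n}(z_i)$.

We use the following known result. It is the rank-one case of
\cite{Let04,Sch26} outside type FII, and \cite[Theorem~2.1]{Han26} in type FII.

\begin{theorem}\label{thm:rankone}
A finite-dimensional simple $U_{J_i}$-module of highest weight $\lambda$ has
nonzero invariant vectors and linear forms for $B_{J_i}$ and $B'_{J_i}$ exactly
when $\lambda\in\fa$ and $n_i(\lambda)\in\NN$. There are parameters $a_{ir}$,
independent of $\lambda$ and with product $Q_i\kappa_i^2$, for which its
spherical function is proportional to $P^i_\lambda$. For ordinary $i$ they are
$\pm\kappa_i,\pm Q_i^{1/2}$, so that $A_i(z)=(1-\kappa_i^2z^2)/(1-z^2)$.
\end{theorem}

Fix these parameters. The \emph{Askey--Wilson algebra} $\cA_i$ is generated by
$L_i$ and $z_i+z_i^{-1}$; compare \cite{Zhe91}. We expand its coefficients in
$z_i^{-1}$.

A formal sum $D=\sum c_{\mu\eta}e^\mu Y^\eta$ with $\mu\in\Gamma$ and
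$\eta\in\Lambda$ has an $e$-support and a $Y$-support. Its \emph{$i$-blocks} are
the partial sums in which $\mu$ and $\eta$ are fixed modulo $\RR\xi_i$. A block
is uniquely of the form $e^\zeta Y^{\zeta'}a$, with $\zeta,\zeta'\perp\xi_i$ and
$a$ a series in $z_i,y_i$. We call $D$ \emph{$i$-local} if $a\in\cA_i$ for
every block, and \emph{local} if it is $i$-local for all $i$.

Let $\cO$ be the ring of series $F=\sum_{\eta\in\Lambda}c_\eta Y^\eta$ with
support bounded above, such that
$F(\lambda)=\sum c_\eta q^{(\eta,\lambda+\rho)}$ converges whenever
$(\lambda+\rho,\delta)>0$. Its subring $\cO^W$ of invariants contains the
orbit sums $m_\omega=\sum_{\eta\in W\omega}Y^\eta$ $(\omega\in\Lambda^+)$.

The algebra $\cM$ of \emph{Macdonald--Koornwinder operators} consists of the
local operators $\sum_{\beta\in\Gamma^+}e^{-\beta}M_\beta$ with $M_\beta\in\cO$
and $Y$-support bounded above. A \emph{Macdonald--Koornwinder function} of
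weight $\lambda$ is a series $\psi$ supported in $\lambda-\Gamma^+$, with
leading term $e^\lambda$, such that
\[
\cM\psi\subset\KK[[p]]\,\psi .
\]
For $\lambda\in\Lambda^+$ we also require $\psi$ to be $W$-invariant. These
definitions involve only the restricted roots and the $a_{ir}$. For a finite
root system, the explicit operators of Macdonald and Koornwinder are local by
the argument of Proposition~\ref{prop:hamiltonian}, so there the definition
returns their polynomials.

Let $\mathcal R=\bigcup_iW\xi_i$. For $\alpha\in W\xi_i$ put
$\mathsf c_\alpha=\kappa_i^{-2}A_i$ if $\alpha$ is positive, and
$\mathsf c_\alpha=A_i$ if it is negative. This is unambiguous. Indeed, distinct
conjugate nodes are joined by a path of simple edges, so they are ordinary, and
their $\kappa_i$ agree because restricted root multiplicities are
$W$-invariant. Macdonald's product is
\begin{equation}\label{eq:C}
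C_\eta=\prod_{\alpha\in\mathcal R}\ \prod_{0\le m<(\eta,\alpha)/(\alpha,\alpha)}
\mathsf c_\alpha\bigl(q^{m(\alpha,\alpha)}e^\alpha\bigr)\qquad(\eta\in\Lambda),
\end{equation}
expanded as a series supported in $-\Gamma^+$.

If $\lambda$ is generic or lies in $\Lambda^+$, then $V(\lambda)$ has a unique
spherical function $\phi_\lambda$ with leading term $e^\lambda$
(Lemma~\ref{lem:existence}).

\begin{theorem}\label{thm:main}
There is an algebra homomorphism $\cO^W\to\cM$, $F\mapsto M_F$, with the
following properties.
\begin{enumerate}
\item Every element of $\cM$ is uniquely of the form
$\sum_{n\ge0}p^nM_{F_n}$.
\item For $\omega\in\Lambda^+$ there is $c\in1+p\KK[[p]]$ such that
\[
M_{m_\omega}-c\sum_{\eta\in W\omega}C_\eta Y^\eta
\]
has $Y$-support in the orbits of dominant weights strictly below $\omega$.
\item Let $\lambda\in\Lambda^+$, or let $\lambda$ be generic with
$(\lambda+\rho,\delta)>0$. Then $M_F\phi_\lambda=F(\lambda)\phi_\lambda$, and
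the Macdonald--Koornwinder functions of weight $\lambda$ are exactly the
elements of $(1+p\KK[[p]])\,\phi_\lambda$.
\end{enumerate}
\end{theorem}

The \emph{critical level} is $(\lambda+\rho,\delta)=0$. There
$Y^{r\delta}=1$ for $r\in\RR$, and we take $Y$-exponents in
$\Lambda_0/\RR\delta$, where $\Lambda_0=\Lambda\cap\delta^\perp$. Blocks and
locality are defined as before. An \emph{elliptic Hamiltonian} is a local
operator with $e$-support in $-\Gamma^+$ and finite $Y$-support in
$\Lambda_0/\RR\delta$. For $\eta\in\Lambda_0$, the product $C_\eta$ depends only
on $\eta$ modulo $\RR\delta$ and is a quotient of theta functions. Let $R_s$ be
the set of shortest roots in $\bigcup_iW\beta_i$.

For generic $\lambda$, let $N_\lambda(p)e^\lambda$ be the part of
$\phi_\lambda$ supported in $\lambda-\NN\delta$, and put
$\bar\phi_\lambda=\phi_\lambda/N_\lambda(p)$.

\begin{theorem}\label{thm:critical}
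\leavevmode
\begin{enumerate}
\item The coefficients of $e^{-\lambda}\bar\phi_\lambda$ are rational functions
of the $q^{(\lambda,\beta_i)}$. They are regular wherever
$2(\lambda+\rho,\beta)\ne(\beta,\beta)$ for all
$\beta\in\Gamma^+\setminus\ZZ\delta$, which includes almost all weights of
critical level.
\item At the critical level, every elliptic Hamiltonian $D$ commutes with the
radial part of the quantum Casimir operator. For critical $\lambda$ as in (1),
$D\bar\phi_\lambda\in\KK[[p]]\,\bar\phi_\lambda$.
\item There is a multiplication operator $V$, unique modulo $\KK[[p]]$, such
that
\begin{equation}\label{eq:hamiltonian}
D_s=\sum_{\eta\in R_s/\ZZ\delta}C_\eta Y^\eta+V
\end{equation}
is an elliptic Hamiltonian. If all nodes are ordinary and $\omega\in\Lambda_0$
satisfies $|(\omega,\alpha)|\le(\alpha,\alpha)$ for all $\alpha\in\mathcal R$,
then so is $D_\omega=\sum_{\eta\in W\omega/\RR\delta}C_\eta Y^\eta$.
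\end{enumerate}
\end{theorem}

The operators $D_\omega$ include those of Ruijsenaars, and $D_s$ includes that
of van Diejen. The proofs are completed in Sections~\ref{sec:operators}
and~\ref{sec:critical}.

\section{Spherical pairs and radial parts}\label{sec:radial}

Call $\lambda\in\fa$ \emph{$i$-generic} if $n_i(\lambda)\in\NN$, and $1$ and the
numbers $(\lambda,\beta_j)$ $(j\ne i)$ are linearly independent over
$\mathbb Q$. A $B'$-invariant form satisfies $fF_j=0$ for $j\in X$, and
\begin{equation}\label{eq:left}
fF_j=-c'_j\,fT_{w_X}(E_{\tau j})K_j^{-1}+s'_j\,f(1-K_j^{-1})\qquad(j\notin X).
\end{equation}

We need the Casimir operator of \cite[6.1]{Lus}, with the bar involution
applied to each term. It is a sum
\[
\Omega=\sum_{\nu\in\sum\NN\alpha_j}\Omega_\nu,\qquad
\Omega_\nu\in U^-_{-\nu}K_{-\nu}U^+_\nu,\quad\Omega_0=1 .
\]
Let $\gamma$ act on weight $\mu$, and on $e^\mu$, by
$\gamma(\mu)=q^{(\mu,\mu+2\rho_{\mathfrak g})}$. Then $\gamma^{-1}\Omega$
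commutes with $U$, and it acts by $\gamma(\lambda)^{-1}$ on a module of highest
weight $\lambda$. For $\beta\in\Gamma^+\setminus\{0\}$ we have
\begin{equation}\label{eq:separate}
\gamma(\lambda-\beta)\ne\gamma(\lambda)\quad
\text{if $\lambda$ is generic or $\lambda,\lambda-\beta\in\Lambda^+$},
\end{equation}
because $(\beta,2\lambda-\beta+2\rho)$ is then irrational or positive.

\begin{lemma}\label{lem:existence}
Let $\lambda$ be generic, $i$-generic, or in $\Lambda^+$. Then $V(\lambda)$ has
a unique spherical function $\phi_\lambda$ with leading term $e^\lambda$. It is
supported in $\lambda-\Gamma^+$, and it is $W$-invariant if
$\lambda\in\Lambda^+$.
\end{lemma}

\begin{proof}
Put $J=X$, $J_i$ or $I$ in the three cases. We claim that $V(\lambda)$ is the
quotient of the Verma module by the singular vectors
$u_j=F_j^{\langle\lambda,\alpha_j^\vee\rangle+1}v_\lambda$ $(j\in J)$. For
$J=I$ this is \cite[6.2.3]{Lus}. In the other cases, a singular vector of weight
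$\lambda-\nu$ in that quotient has $\gamma(\lambda-\nu)=\gamma(\lambda)$.
Genericity forces $\nu$ to be supported on $J$. The vector then lies in the
simple $U_J$-module generated by $v_\lambda$, so $\nu=0$.

Choose a monomial basis $F_{\mathbf j}$ of $U^-$, and let $B'_{\mathbf j}$ be
the corresponding monomials in the $B'_j$, where $B'_j=F_j$ for $j\in X$. By
\cite[Propositions~6.1 and~6.2]{Kol14}, they form a basis of $U$ as a right
$U^0U^+$-module, and of $B'$ as a right module over $U_\bullet\cap U^0U^+$.
Hence $f(b'v_\lambda)=\eps(b')$ defines an invariant form on the Verma module,
unique up to a scalar, and $Uu_j=B'u_j$. So $f$ descends to $V(\lambda)$ if all
$f(u_j)$ vanish. For $j\in X$ this holds because $u_j=F_jv_\lambda$. For
$j\in J_k\subset J$, the restriction of $f$ to
$U_{J_k}v_\lambda=B'_{J_k}v_\lambda$ is the only invariant form up to a scalar.
By Theorem~\ref{thm:rankone} it factors through the finite-dimensional quotient,
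so $f(u_j)=0$.

The same construction applies to $B$. Since $\varrho(B)=B$, the contravariant
form identifies $B$-invariant forms with $B$-invariant vectors of
$\prod_\mu V(\lambda)_\mu$. This proves existence and uniqueness.

If $f$ is nonzero on a weight $\mu\ne\lambda$, then by \eqref{eq:left} it is
nonzero on some $\mu+2\tilde\alpha_j$ with $j\notin X$, or on some
$\mu+\alpha_j$ with $j\in\mathcal S$. Induction gives the support. For
$\lambda\in\Lambda^+$, the module $V(\lambda)$ is a direct sum of
finite-dimensional simple $U_{J_i}$-modules. So $\phi_\lambda$ is a sum of
multiples of the $\sigma_i$-invariant polynomials $P^i_\mu$, for every $i$.
\end{proof}

For $x\in U$ and a spherical pair $(f,v)$, put
$\phi[x]=\sum_\mu q^{-(\rho,\mu)}f((xv)_\mu)e^\mu$.

\begin{lemma}\label{lem:radial}
For $x\in U$ there is a unique operator
$\Rad(x)=\sum_{\beta\in\Gamma^+}e^{-\beta}r_\beta$, with $r_\beta$ in the span
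of the $Y^\eta$ $(\eta\in\RR\Gamma)$, such that $\phi[x]=\Rad(x)\phi_{f,v}$ for
all spherical pairs. Moreover:
\begin{enumerate}
\item the $Y$-support of $\Rad(x)$ is finite, and it lies in $-\Gamma^+$ for
$x=\Omega_\nu$;
\item if $x\in U^-_{-\nu}U$ and $r_\beta\ne0$, then
$\beta-\nu\in\sum_j\NN\alpha_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^\flat$ be generated by $U_\bullet$, by $F_j$ and $E_jK_j^{-1}$
$(j\notin X)$, and by $K_{-\beta_i}$ $(i\in\bar I)$. Filter it by placing
$U_\bullet$ in degree $0$ and the other generators in degree $1$. It contains
every $\Omega_\nu$, and the summands of $B_j$ and $B'_j$ lie in $U^\flat_1$.
The defining relations show that $U^\flat_n$ is spanned by monomials of degree
at most $n$, ordered as $F$'s, then $K$'s, then $EK^{-1}$'s. We claim that
\begin{equation}\label{eq:iwasawa}
U^\flat_n\subset
\Span\{K_{-\beta}:\beta\in\Gamma^+,\ \hgt\beta\le n\}
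+\sum_{j\notin X}F_jU^\flat_{n-1}+\sum_{j\in X}F_jU+UB_+,
\end{equation}
where $B_+=B\cap\ker\eps$.

This is clear for an ordered monomial, unless it ends in
$E_{\tau j}K_{\tau j}^{-1}$ with $j\notin X$. The element
$T_{w_X}^{-1}(E_{\tau j})\in U^+$ lies in $U_\bullet E_{\tau j}U_\bullet$ by its
weight. Applying $T_{w_X}$ gives
\[
E_{\tau j}K_{\tau j}^{-1}\in U_\bullet\,T_{w_X}(E_{\tau j})K_j^{-1}\,U_\bullet
\subset U_\bullet(s_j-s_jK_j^{-1}-F_j)+UB_+ .
\]
This substitution does not raise the degree, and it lowers the number of
factors $E_k$ with $k\notin X$. Induction on that number proves
\eqref{eq:iwasawa}.

The last two summands of \eqref{eq:iwasawa} contribute nothing to $\phi[x]$.
We also have $\phi[K_\nu x]=T_{\tilde\nu}\phi[x]$, and \eqref{eq:left} gives
\[
\phi[F_jx]=-c'_jq^{(\rho,2\tilde\alpha_j)}e^{-2\tilde\alpha_j}
\phi[T_{w_X}(E_{\tau j})K_j^{-1}x]
+s'_jq^{(\rho,\alpha_j)}e^{-\alpha_j}\phi[(1-K_j^{-1})x].
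\]
So for $x\in U^\flat_n$, the series $\phi[x]$ is a finite combination of terms
$T_{-\beta}\phi_{f,v}$ with $\hgt\beta\le n$, and of terms $e^{-\beta}\phi[x']$
with $\beta>0$ and $x'\in U^\flat_n$. The coefficients do not depend on the
pair. Iteration converges because weights are bounded above. Since
$U=\sum_\nu K_\nu U^\flat$, this proves existence and (1).

In a nonzero operator of the stated form, take $\beta$ minimal with
$r_\beta\ne0$. Generic weights are stable under translation by $\Lambda$, so
independence of characters gives a generic $\lambda$ with
$r_\beta(\lambda)\ne0$. Then $e^{\lambda-\beta}$ occurs in the image of
$\phi_\lambda$. This proves uniqueness. It also proves (2), because all weights
of $xv$ lie in $\lambda-\nu-\sum_j\NN\alpha_j$.
\end{proof}

By (2), the sum $R=\sum_\nu\Rad(\Omega_\nu)$ converges, and its
$e^0$-coefficient is $1$. The radial part of the Casimir operator
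$\gamma^{-1}\Omega$ is $\gamma^{-1}R$. We work with its inverse $H=R^{-1}\gamma$,
which satisfies
\begin{equation}\label{eq:heat}
H\phi_\lambda=\gamma(\lambda)\phi_\lambda .
\end{equation}
For $\mu\in\fa$ we have
\begin{equation}\label{eq:gauss}
\gamma e^\mu\gamma^{-1}=q^{(\mu,\mu)}e^\mu Y^{2\mu}.
\end{equation}
The proof of Lemma~\ref{lem:radial} also applies to $U_{J_i}$ and its Casimir
operator $\Omega_{J_i}$. It gives a series $R_i$ in $e^{-\beta_i}$ and
$Y^{-\beta_i}$. By Theorem~\ref{thm:rankone}, $H_i=R_i^{-1}\gamma$ satisfies
\begin{equation}\label{eq:heati}
H_iP^i_\lambda=\gamma(\lambda)P^i_\lambda .
\end{equation}

Fix $i$ and put $J=J_i$. The \emph{depth} of $\sum\nu_j\alpha_j$ is
$\sum_{j\notin J}\nu_j$. Let $\mathcal N$ be the set of $\nu$ such that $-\nu$
is a weight of $U^-/\sum_{j\in J}F_jU^-$. The character of this space is the
product of $(1-e^{-\alpha})^{-\operatorname{mult}\alpha}$ over the positive
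roots of positive depth. So the space is finite-dimensional in each depth, and
one-dimensional in depth zero.

\begin{lemma}\label{lem:factor}
As operators on modules, $\Omega=\Omega_J\Omega^J$, where $\Omega^J$ commutes
with $U_J$ and
\[
\Omega^J=1+\sum_{\nu\in\mathcal N\setminus\{0\}}x_\nu,\qquad
x_\nu\in U^-_{-\nu}U .
\]
\end{lemma}

\begin{proof}
Lusztig's algebra $\mathbf f$ is the tensor product of $\mathbf f_J$ and the
orthogonal complement of $\sum_{j\in J}\theta_j\mathbf f$, compatibly with its
bilinear form \cite[38.1--38.2]{Lus}. The quasi-$R$-matrix factors accordingly.
Applying the antipode to its first leg, multiplying, and taking bars gives
\[
\Omega=\sum_tu^-_t\,\Omega_J\,u^+_t,\qquad
u^-_t\in U^-_{-\nu_t}K_{-\nu_t},\quad u^+_t\in U^+_{\nu_t},\quad
\nu_t\in\mathcal N .
\]
There are finitely many $t$ in each depth, and the term of depth zero is
$\Omega_J$.

We show that for each $u\in U^+$ there is $u'\in U$ with
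$\Omega_Ju=u'\Omega_J$. Conjugation by $\gamma$ preserves $U$, so it suffices to
prove this for $Z=\gamma^{-1}\Omega_J$, which commutes with $U_J$. We may take
$u=E_k$ with $k\notin J$. By the Serre relations,
$\mathcal V=\operatorname{ad}(U_J)E_k$ is a finite-dimensional simple
$U_J$-module. The action map $\mathcal V\tens M\to M$ is $U_J$-linear, so it
commutes with $Z$. By Drinfeld's formula \cite{Dri90}, $Z$ acts on
$\mathcal V\tens M$ as $(\mathsf R_{21}\mathsf R)^{-1}(Z\tens Z)$, where
$\mathsf R$ is the $R$-matrix of $U_J$. Here $Z$ is scalar on $\mathcal V$, and
$(\mathsf R_{21}\mathsf R)^{-1}$ acts by an element of
$\operatorname{End}(\mathcal V)\tens U_J$ that is independent of $M$. Hence
$ZE_k\in\mathcal VU_JZ$.

Thus $\Omega=\Omega^J\Omega_J$ with $\Omega^J$ of the stated form. Finally,
$\Omega^J=(\gamma^{-1}\Omega)Z^{-1}$ commutes with $U_J$, and hence with
$\Omega_J$.
\end{proof}

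\section{Band operators in rank one}\label{sec:rankone}

Fix a node and drop its index from $z,y,Q,\kappa,A,L,\cA$ and $P_{i,n}$. Put
$T=T_{\xi_i}$ and $S=z+z^{-1}$, so that $y=\kappa T$. For a Laurent polynomial
$h$, set
\[
D_h=h(z)A(z)(T-1)+h(z^{-1})A(z^{-1})(T^{-1}-1).
\]

\begin{lemma}\label{lem:member}
\leavevmode
\begin{enumerate}
\item Every $D_h$ lies in $\cA$. If the node is ordinary, so does
$D'_h=h(z)A(z)T+h(z^{-1})A(z^{-1})T^{-1}$.
\item Let $N=n_i(\beta_i)$ and $a(z)=h(z)\prod_{0\le m<N}A(Q^mz)$. If
$a(z)+a(z^{-1})+w(z)\in\KK[S]$, then $a(z)T^N+a(z^{-1})T^{-N}+w(z)\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:AW} gives $D_1\in\cA$. With
$h_0=(Q-1)z+(Q^{-1}-1)z^{-1}$, we have $D_1S-SD_1=D_{h_0}+D_1(S)$, and
$D_1(S)\in\KK[S]$. Since $1$ and $h_0$ generate $\KK[z^{\pm1}]$ over $\KK[S]$,
every $D_h$ lies in $\cA$. A symmetric rational function has no simple pole at
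$z=\pm1$. At an ordinary node this gives $D'_h-D_h\in\KK[S]$.

For (2), subtract $D_h$ if $N=1$, and $D'_hD'_1$ if $N=2$. The difference is a
multiplication operator whose value on $1$ lies in $\KK[S]$.
\end{proof}

Write $L=\mathsf c(z)y+b(z)+A(z^{-1})y^{-1}$, where $\mathsf c=\kappa^{-2}A$. At
$z=\infty$ the three coefficients equal $1,0,1$. There is therefore a unique
series
\[
\Psi_i=\sum_{k\ge0}z^{-k}\psi_k(y),\qquad \psi_0=1,\qquad
L\Psi_i=\Psi_i\,(y+y^{-1}),
\]
with rational $\psi_k$. The recursion for $\psi_k$ divides by
$(Q^{-k}-1)y+(Q^k-1)y^{-1}$. It shows that $\psi_k$ is regular at $y=\infty$,
and that $P_n$ agrees with $\Psi_iz^n$ to any prescribed relative order in
$z^{-1}$ once $n$ is large. Put $g_i(z)=\sum_kz^{-k}\psi_k(\infty)$. The terms
of top degree in $y$ give
\begin{equation}\label{eq:g}
g_i\,y\,g_i^{-1}=\mathsf c(z)y .
\end{equation}
The comparison with $P_n$ and \eqref{eq:heati} also give
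$H_i\Psi_i=\Psi_i\gamma$.

A \emph{band operator} is a finite sum $D=\sum_ma_m(z)T^m$, with
$a_m\in\KK((z^{-1}))$, for which there is $r$ such that
$DP_n\in\Span\{P_{n'}:|n'-n|\le r\}$ for all $n\in\NN$.

\begin{proposition}\label{prop:band}
The band operators are exactly the elements of $\cA$. They satisfy
$a_{-m}(z)=a_m(z^{-1})$. An element of $\cA$ whose expansion contains no
positive power of $z$ is a polynomial in $L$.
\end{proposition}

\begin{proof}
The three-term recurrence shows that elements of $\cA$ are band operators.
Conversely, let $D=\sum_{|m|\le N}a_mT^m$ be a band operator. As in
\cite[Lemma~6.1]{Han26}, the equations
\[
\sum_ma_m(z)\,(Q^mz+Q^{-m}z^{-1})^j=DS^j\in\KK[S]\qquad(0\le j\le2N)
\]
form a Vandermonde system. Hence the $a_m$ are rational and
$a_{-m}(z)=a_m(z^{-1})$. If $N=0$, then $D\in\KK[S]$.

Let $N>0$, and write $\Psi_i^{-1}D\Psi_i=\sum_kz^{-k}d_k(y)$ with rational
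$d_k$. For fixed $k$ and large $n$, the value $d_k(\kappa Q^n)$ is the
coefficient of $P_{n-k}$ in $DP_n$. So $d_k=0$ for $|k|>r$. Now expand at
$y=\infty$. The part of degree $N$ in $y$ is $g_i^{-1}a_NT^Ng_i=h(z)y^N$, and
$h$ is a Laurent polynomial because only finitely many $d_k$ are nonzero. By
\eqref{eq:g} and symmetry,
\begin{equation}\label{eq:top}
a_NT^N=h(z)\bigl(\mathsf c(z)y\bigr)^N,\qquad
a_{-N}T^{-N}=h(z^{-1})\bigl(A(z^{-1})y^{-1}\bigr)^N .
\end{equation}
Thus $D-\kappa^{-1}D_hL^{N-1}$ is a band operator of smaller order, and
induction gives $D\in\cA$.

If no positive power of $z$ occurs in $D$, then \eqref{eq:top} forces $h$ to be
constant. Subtract $hL^N$ and use induction again.
\end{proof}

\begin{lemma}\label{lem:twist}
We have $H_i\cA H_i^{-1}\subset\cA$.
\end{lemma}

\begin{proof}
By \eqref{eq:heati}, $H_i$ commutes with $L$. Put $t=\kappa Q^n$ and
$x_n=t+t^{-1}$. Conjugation by $H_i$ multiplies the matrix entry of $S$ from
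$P_n$ to $P_{n'}$ by $Qt^2$, $1$ or $Qt^{-2}$, for $n'=n+1$, $n$ or $n-1$. In
each case this factor equals
\[
1+\frac{1+Q^{-1}}{(Q-Q^{-1})^2}(x_{n'}-x_n)(Qx_{n'}-x_n).
\]
Therefore
\[
H_iSH_i^{-1}=S+\frac{1+Q^{-1}}{(Q-Q^{-1})^2}
\bigl(QL^2S-(1+Q)LSL+SL^2\bigr).
\]
These identities hold on all $P_n$. They hold as identities of series, since
the leading coefficient of a difference would be a Laurent polynomial in $y$
vanishing at every $\kappa Q^n$.
\end{proof}

\section{Locality of the radial Casimir operator}\label{sec:local}

\begin{proposition}\label{prop:local}
For every $i\in\bar I$ we have $H=G_iH_i$, where $G_i$ and $G_i^{-1}$ are
$i$-local. Each of them is $1$ plus a sum of blocks $e^\zeta Y^{\zeta'}a$ in
which $-\zeta$ has positive depth, with finitely many blocks for each $\zeta$.
Their $e$-supports and $Y$-supports lie in $-\Gamma^+$.
\end{proposition}

\begin{proof}
Put $J=J_i$ and $R^J=1+\sum_\nu\Rad(x_\nu)$, with $x_\nu$ from
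Lemma~\ref{lem:factor}. By Lemma~\ref{lem:radial}, the sum converges, its part
of depth zero is $1$, and its part in each depth has finite $Y$-support. For a
spherical pair $(f,v)$, the vector $\Omega^Jv$ is $B_J$-invariant. So
$(f,\Omega^Jv)$ is a spherical pair for $U_J$, and
\[
R\phi_{f,v}=\phi[\Omega_J\Omega^J]=R_i\,\phi[\Omega^J]=R_iR^J\phi_{f,v}.
\]
The uniqueness argument of Lemma~\ref{lem:radial} gives $R=R_iR^J$. Thus
$R^J=H_iH^{-1}$, and its $Y$-support lies in $-\Gamma^+$. We put
$G_i=(R^J)^{-1}$. By the geometric series, it remains to prove that $R^J$ is
$i$-local.

Let $\lambda$ be $i$-generic. Then $V(\lambda)$ is a direct sum of
finite-dimensional simple $U_J$-modules. Their highest weights are weights of
$V(\lambda)/\sum_{j\in J}F_jV(\lambda)$, so they lie in $\lambda-\mathcal N$.
Theorem~\ref{thm:rankone} gives
\[
\phi_\lambda=P^i_\lambda+\sum_\nu k_\nu(\lambda)P^i_{\lambda-\nu},\qquad
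k_\nu(\lambda)\in\KK,
\]
where $\nu\in(\mathcal N\cap\Gamma)\setminus\{0\}$ and $n_i(\lambda-\nu)\ge0$.
These weights $\lambda-\nu$ are again $i$-generic, so the relation can be
inverted by induction on depth. By \eqref{eq:heat} and \eqref{eq:heati},
$R^JP^i_\lambda$ is therefore a sum of multiples of $P^i_{\lambda-\nu}$, with
$\nu$ in the monoid generated by $\mathcal N$. This monoid is finite in each
depth and does not depend on $\lambda$.

Fix $\zeta$, and let $e^\zeta Y^{\zeta'}a_{\zeta'}$ be the finitely many
corresponding blocks of $R^J$. Each $a_{\zeta'}$ has finite order. We have shown
that for some $r$ and all $i$-generic $\lambda$,
\[
\sum_{\zeta'}q^{(\zeta',\lambda+\rho)}a_{\zeta'}P_{i,n}
\in\Span\{P_{i,n'}:|n'-n|\le r\},\qquad n=n_i(\lambda).
\]
Translation of $\lambda$ by $\Lambda\cap\xi_i^\perp$ preserves $n$ and
$i$-genericity. The vectors $\zeta'\in\RR\Gamma\cap\xi_i^\perp$ define distinct
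characters of this group. Hence each $a_{\zeta'}$ is a band operator, and it
lies in $\cA_i$ by Proposition~\ref{prop:band}.
\end{proof}

The next lemma is where affine type is essential. It holds for $Y$-exponents in
$\Lambda$ and for $Y$-exponents in $\Lambda_0/\RR\delta$.

\begin{lemma}\label{lem:rigid}
Let $\mu$ be a maximal element of the $e$-support of a local operator. Then
$\mu\in\ZZ\delta$, and the coefficient of $e^\mu$ is a $W$-invariant series
in $Y$.
\end{lemma}

\begin{proof}
Let $e^\zeta Y^{\zeta'}a$ be an $i$-block in which $e^\mu$ occurs. By
maximality, the highest power of $z_i$ in $a$ is $n_i(\mu)$. If
$n_i(\mu)\le0$, then $a=h(L_i)$ for a nonzero polynomial $h$, by
Proposition~\ref{prop:band}. Its $z_i^0$-coefficient is $h(y_i+y_i^{-1})\ne0$.
Thus $n_i(\mu)\ge0$ for all $i$. Since $(\mu,\delta)=0$ and all coefficients of
$\delta$ are positive, every $n_i(\mu)$ vanishes. So $\mu\in\ZZ\delta$, and
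every $i$-block contributes a $\sigma_i$-invariant term to the coefficient of
$e^\mu$.
\end{proof}

Let $\mathcal F_i$ be the ring of series $\sum_\zeta e^\zeta h_\zeta(z_i)$,
where the $h_\zeta$ are rational and $\zeta$ runs over the projection to
$\xi_i^\perp$ of a subset of $\Gamma$ that is bounded above. The reflection
$\sigma_i$ acts on it by $z_i\mapsto z_i^{-1}$. Such a series is $i$-local, as
a multiplication operator, exactly when all $h_\zeta$ are symmetric Laurent
polynomials. A local multiplication operator with support bounded above lies in
$\KK((p))$: subtract its part in $\KK((p))$ and apply Lemma~\ref{lem:rigid}.

Put $\mathsf C_\eta=q^{(\rho,\eta)}C_\eta\in\mathcal F_i$, so that
$C_\eta Y^\eta=\mathsf C_\eta T_\eta$. The reflection $\sigma_i$ changes the
sign of no element of $\mathcal R$ except $\pm\xi_i$, and
$q^{(\rho,\sigma_i\eta)}=\kappa_i^{-2n_i(\eta)}q^{(\rho,\eta)}$. Hence
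\begin{equation}\label{eq:equivariant}
\sigma_i\mathsf C_\eta=\mathsf C_{\sigma_i\eta}.
\end{equation}

\section{The Macdonald--Koornwinder operators}\label{sec:operators}

By \eqref{eq:gauss}, the equation $H\Psi=\Psi\gamma$ has a unique solution
\[
\Psi=\sum_{\beta\in\Gamma^+}e^{-\beta}\Psi_\beta(Y),\qquad\Psi_0=1,
\]
with rational coefficients. The recursion for $\Psi_\beta$ divides by
$1-q^{(\beta,\beta)}Y^{-2\beta}$. By \eqref{eq:separate} and \eqref{eq:heat},
$\phi_\lambda=\Psi e^\lambda$ for generic $\lambda$. We also regard $\Psi$ as a
power series in all $e^{-\beta_j}$ and $Y^{-\beta_j}$.

\begin{lemma}\label{lem:kernel}
For every $i$, the series $\Psi\Psi_i^{-1}$ and its inverse are $i$-local. The
$Y^0$-coefficient of $\Psi$ is a unit of $\KK[[p]]$ times
\[
g=\prod_{\alpha\in\mathcal R,\ \alpha>0}g_\alpha(e^\alpha),\qquad
\text{where $g_\alpha=g_i$ for $\alpha\in W\xi_i$.}
\]
\end{lemma}

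\begin{proof}
We have $\Psi=H^n\gamma^{-n}\cdot\gamma^n\Psi\gamma^{-n}$, and the last factor
tends to $1$ by \eqref{eq:gauss}. So $\Psi=\lim H^n\gamma^{-n}$, and likewise
$\Psi_i=\lim H_i^n\gamma^{-n}$. By Proposition~\ref{prop:local},
\[
\Psi\Psi_i^{-1}=\lim_{n\to\infty}H^nH_i^{-n}
=G_i\cdot H_iG_iH_i^{-1}\cdot H_i^2G_iH_i^{-2}\cdots .
\]
By \eqref{eq:gauss} and Lemma~\ref{lem:twist}, conjugation by $H_i^m$ sends a
block $e^\zeta Y^{\zeta'}a$ of $G_i-1$ into $e^\zeta Y^{\zeta'+2m\zeta}\cA_i$.
The depth of $-\zeta'-2m\zeta$ is at least $2m$. So each block of the product
receives finitely many contributions, and the product is $i$-local. Its part
with $e$-exponents of depth zero is $1$, so its inverse is $i$-local too.

A block of $\Psi\Psi_i^{-1}$ with $\zeta'=0$ has a $\sigma_i$-stable
$Y$-support contained in $-\NN\beta_i$. It is therefore a multiplication
operator. Hence the $Y^0$-coefficient of $\Psi$ is $g_i(z_i)$ times an $i$-local
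series. The series $g_i(z_i)/g$ is also $i$-local, since $\sigma_i$ permutes the
positive elements of $\mathcal R$ other than $\xi_i$. So the quotient of the
$Y^0$-coefficient by $g$ is local, and lies in $1+p\KK[[p]]$.
\end{proof}

\begin{lemma}\label{lem:converge}
For $F\in\cO^W$, the operator $M_F=\Psi F\Psi^{-1}$ belongs to $\cM$.
\end{lemma}

\begin{proof}
The $i$-blocks of $F$ have the form $Y^{\zeta'}h(y_i+y_i^{-1})$ with $h$ a
polynomial. Conjugation by $\Psi_i$ turns them into $Y^{\zeta'}h(L_i)$. By
Lemma~\ref{lem:kernel}, $M_F$ is local. Its $Y$-support is bounded above, and
locality makes it $W$-stable. For $\beta\in\Gamma\setminus\ZZ\delta$, the orbits
of $\beta$ and $-\beta$ both contain vectors with a positive coefficient. So the
$Y$-support meets every line $\eta+\ZZ\beta$ in a finite set.

It remains to prove convergence. Each $e$-coefficient of $M_F$ becomes an
element of $\cO$ after multiplication by finitely many binomials
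$1-cY^{-2\beta}$, where $\beta>0$, and $c=1$ if $\beta\in\ZZ\delta$. Finiteness
on lines is preserved under these multiplications. So it suffices to show that
$G\in\cO$ whenever $G$ is finite on lines and $G'=(1-cY^{-2\beta})G\in\cO$.

If $\beta\in\ZZ\delta$, the binomial is a unit of $\cO$. Otherwise fix $\lambda$
with $(\lambda+\rho,\delta)>0$ and evaluate all terms at $\lambda$. On each line
$\eta+2\ZZ\beta$, both series are Laurent polynomials. The Gauss norm is
multiplicative, and that of the binomial is at least $1$. So on each line the
largest term of $G$ is at most the largest term of $G'$. Hence the terms of $G$
tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The map $F\mapsto M_F$ is a homomorphism, and the $e^0$-coefficient of $M_F$
is $F$.

(1) Let $M\in\cM$ be nonzero. By Lemma~\ref{lem:rigid}, its terms
$e^{-\beta}M_\beta$ with $\beta$ of least height reduce to a single term $p^nF$,
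with $F\in\cO^W$. Subtracting $p^nM_F$ increases the least height and keeps the
bound on the $Y$-support. Iteration gives the expansion and its uniqueness.

(2) The $Y$-support of $M_{m_\omega}$ is $W$-stable and lies in
$\omega-\Gamma^+$. By Lemma~\ref{lem:kernel} and \eqref{eq:g}, the term with
exponent $\omega$ is $c\,gY^\omega g^{-1}=c\,C_\omega Y^\omega$, where
$c\in1+p\KK[[p]]$. In an $i$-local operator, $\sigma_i$ carries the coefficient
of $T_\eta$ to that of $T_{\sigma_i\eta}$. Now \eqref{eq:equivariant} gives the
terms for all $\eta\in W\omega$.

(3) For generic $\lambda$, clear denominators in each coefficient of
$M_F\Psi=\Psi F$ and evaluate at $\lambda$. This gives
$M_F\phi_\lambda=F(\lambda)\phi_\lambda$. For $\lambda\in\Lambda^+$, note that
$M_F$ commutes with $H=\Psi\gamma\Psi^{-1}$, and that it preserves $W$-invariant
series because it is local. Thus $M_F\phi_\lambda-F(\lambda)\phi_\lambda$ is
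$W$-invariant, satisfies \eqref{eq:heat}, and has no term $e^\lambda$. If it
were nonzero, a maximal exponent would be dominant and would contradict
\eqref{eq:separate}. By (1), $\phi_\lambda$ is a Macdonald--Koornwinder function
in both cases. Since $\KK[[p]]\subset\cM$, multiplication by $1+p\KK[[p]]$
preserves such functions.

Conversely, let $\psi$ be a Macdonald--Koornwinder function of weight $\lambda$.
After such a multiplication, $\chi=\psi-\phi_\lambda$ has no exponent in
$\lambda-\NN\delta$. Suppose $\chi\ne0$, and let $\lambda-\beta$ be an exponent
of $\chi$ with $\beta$ of least height. If $\lambda\in\Lambda^+$, then
$\lambda-\beta\in\Lambda^+$ by $W$-invariance. Write $M_F\psi=c\psi$ with
$c\in\KK[[p]]$. Then $c(0)=F(\lambda)$ and
\[
(M_F-c)\chi=(c-F(\lambda))\phi_\lambda .
\]
The left side shows that $c-F(\lambda)$ has no term $p^n$ with
$\hgt(n\delta)<\hgt\beta$. As $\beta\notin\NN\delta$, the term
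$e^{\lambda-\beta}$ does not occur on the right. Hence
$F(\lambda-\beta)=F(\lambda)$ for all $F\in\cO^W$.

For $\omega\in\Lambda^+$ we have
$\log|m_\omega(\lambda)|=(\omega,(\lambda+\rho)^+)$, where the superscript
denotes the dominant $W$-conjugate. Since $\Lambda^+$ spans $\fa$, the weights
$\lambda+\rho$ and $\lambda-\beta+\rho$ are conjugate. So
$\gamma(\lambda-\beta)=\gamma(\lambda)$, contrary to \eqref{eq:separate}.
\end{proof}

\section{The critical level and elliptic Hamiltonians}\label{sec:critical}

\begin{proposition}\label{prop:hamiltonian}
Part (3) of Theorem~\ref{thm:critical} holds.
\end{proposition}

\begin{proof}
Fix $i$ and $\eta\in\Lambda_0$. The product of the factors of \eqref{eq:C} with
$\alpha\ne\pm\xi_i$ has Laurent polynomial coefficients in $\mathcal F_i$. By
\eqref{eq:equivariant}, $\mathsf C_\eta T_\eta$ is $i$-local if $n_i(\eta)=0$.
By Lemma~\ref{lem:member}(1),
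$\mathsf C_\eta T_\eta+\mathsf C_{\sigma_i\eta}T_{\sigma_i\eta}$ is $i$-local if
$i$ is ordinary and $n_i(\eta)=1$. This proves the claim for $D_\omega$.

By \cite[Proposition~6.3]{Kac90}, $R_s+\delta=R_s$ and $W$ is transitive on
$R_s/\ZZ\delta$. Let $\eta\in R_s$ with $\eta\notin\pm\beta_i+\ZZ\delta$. The
Cauchy--Schwarz inequality gives $|\langle\eta,\beta_i^\vee\rangle|\le1$, and
this number is even unless $i$ is ordinary. So these terms of
\eqref{eq:hamiltonian} are covered by the first paragraph. By
Lemma~\ref{lem:member}(2), $D_s$ is local provided that, for every $i$,
\begin{equation}\label{eq:cousin}
V+V_i\text{ is $i$-local},\qquad
V_i=\begin{cases}\mathsf C_{\beta_i}+\mathsf C_{-\beta_i}&\beta_i\in R_s,\\
0&\text{otherwise}.\end{cases}
\end{equation}

Fix $\eta_0\in R_s$, and put $u=q^{(\eta_0,\eta_0)/2}$. The factors of
$C_{\eta_0}$ with $\alpha\in\RR\eta_0+\RR\delta$ form a function
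$a(e^{\eta_0})$. Here $a(z)$ is a quotient of theta functions over $\KK((p))$,
and $a(p^2z)/a(z)$ is constant. Its poles at the points $z=\pm p^m/u$
$(m\in\ZZ)$ are at most simple. Choose a meromorphic function $b(z)$ such that:
\begin{itemize}
\item $r=b/a$ satisfies $r(p^2z)=q^{2(\rho,\delta)}r(z)$;
\item $b-q^{m(\rho,\delta)}a$ is regular at $z=\pm p^m/u$, for every $m$;
\item any other pole of $b$ is simple and lies in $p^{2\ZZ}$.
\end{itemize}
These conditions prescribe principal parts for a section of a line bundle of
degree one on the Tate curve with period $p^2$. Such a bundle has $H^1=0$, so
$b$ exists.

The orbit $W\eta_0$ is stable under translation by $2\delta$. Since
$\mathsf C_{\eta+m\delta}=q^{m(\rho,\delta)}\mathsf C_\eta$, the series
$\mathsf C_\eta\,r(e^\eta)$ depends only on $\eta\in W\eta_0$ modulo
$2\ZZ\delta$. Put
\[
V=-\frac1k\sum_{\eta\in W\eta_0/2\ZZ\delta}\mathsf C_\eta\,r(e^\eta),
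\]
where $k\in\{1,2\}$ is the degree of the map
$W\eta_0/2\ZZ\delta\to R_s/\ZZ\delta$.

By \eqref{eq:equivariant}, $V+V_i$ is $\sigma_i$-invariant in $\mathcal F_i$.
The summand for $\eta$ is a constant times $b(e^\eta)$ times the factors of
$C_\eta$ with $\alpha\notin\RR\eta+\RR\delta$. If
$\eta\notin\pm\beta_i+\ZZ\delta$, its coefficients in $\mathcal F_i$ have at
most simple poles at $z_i=\pm1$, and no other poles with $z_i\ne0,\infty$. If
$\eta+m\delta=\pm\beta_i$, the same holds for
$\mathsf C_\eta r(e^\eta)-\mathsf C_{\pm\beta_i}$, by the second condition on
$b$. Symmetry removes the simple poles at $\pm1$. This proves
\eqref{eq:cousin}.

The support of $V$ is bounded above. After we subtract the part of $V$ in
$\KK((p))$, Lemma~\ref{lem:rigid} places all maximal $e$-exponents of $D_s$ in
$-\NN\delta$. So $D_s$ is an elliptic Hamiltonian. Two choices of $V$ differ by
a local multiplication operator, and hence by an element of $\KK[[p]]$.
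\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
(1) Put $N=\sum_{n\ge0}p^n\Psi_{n\delta}(Y)$ and $\Phi=\Psi N^{-1}$. Since $p$
commutes with $Y^\eta$ for $\eta\in\Lambda_0$, we have
$\bar\phi_\lambda=\Phi e^\lambda$, and $\Phi_{n\delta}=0$ for $n>0$. Moreover,
\begin{equation}\label{eq:Phi}
H\Phi=\Phi\,\Xi\gamma,\qquad \Xi=N\gamma N^{-1}\gamma^{-1},
\end{equation}
where $\Xi$ is a power series in $p$ with constant term $1$ and coefficients
rational in $Y$. For $\beta>0$, the $e^{-\beta}$-coefficient of \eqref{eq:Phi}
expresses
\[
(1-q^{(\beta,\beta)}Y^{-2\beta})\Phi_\beta+\Xi_\beta
\]
as a polynomial in the $Y^{-\beta_j}$ and in earlier coefficients of $\Phi$ and
$\Xi$. For $\beta\in\ZZ\delta$ this determines $\Xi_\beta$ without a division.
For $\beta\notin\ZZ\delta$ it determines $\Phi_\beta$. So the denominators of
$\Phi$ and $\Xi$ are products of factors $1-q^{(\beta,\beta)}Y^{-2\beta}$ with
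$\beta\notin\ZZ\delta$. This proves (1), and shows that \eqref{eq:Phi}
specializes to the critical level.

(2) Work at the critical level, and put $E=HDH^{-1}-D$. For each $i$, the
operator $D$ has finitely many blocks $e^\zeta Y^{\zeta'}a$ for each $\zeta$. By
Lemma~\ref{lem:twist} and Proposition~\ref{prop:local}, conjugation by
$H=G_iH_i$ preserves the $i$-local operators with this property. Hence $E$ is
local.

Put $D'=\Phi^{-1}D\Phi$. By \eqref{eq:Phi},
\begin{equation}\label{eq:E}
\Phi^{-1}E\Phi=(\Xi\gamma)D'(\Xi\gamma)^{-1}-D' .
\end{equation}
Conjugation by $\Xi\gamma$ preserves $e$-exponents modulo $\ZZ\delta$. It fixes
every term with $e$-exponent in $\ZZ\delta$, by \eqref{eq:gauss} and
$Y^\delta=1$. So \eqref{eq:E} has no $e$-exponent in $\ZZ\delta$. If $E\ne0$,
then $E$ and $\Phi^{-1}E\Phi$ have the same terms of least height, and by
Lemma~\ref{lem:rigid} their exponent lies in $\ZZ\delta$. This contradiction
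shows that $E=0$.

Now suppose that $D'_\beta\ne0$ for some $\beta\notin\ZZ\delta$, and take such a
$\beta$ of least height. The $e^{-\beta}$-coefficient of \eqref{eq:E} is then
$(q^{(\beta,\beta)}Y^{-2\beta}-1)D'_\beta\ne0$, which is impossible. So $D'$ is
a power series in $p$. The terms of $D\Phi=\Phi D'$ with $e$-exponents in
$\ZZ\delta$ show that $D'$ has only the denominators of $\Phi$. Applying this
identity to $e^\lambda$ gives $D\bar\phi_\lambda=D'(\lambda)\bar\phi_\lambda$,
with $D'(\lambda)\in\KK[[p]]$.

Part (3) is Proposition~\ref{prop:hamiltonian}.
\end{proof}

For the $q$-Onsager algebra, take $\mathfrak g=\widehat{\mathfrak{sl}}_2$ with
$(\alpha_i,\alpha_i)=2$, $X=\varnothing$ and $\tau=\operatorname{id}$. Then
$\xi_i=\beta_i=\alpha_i$ for $i=0,1$. Write
$s_i=(x_i-x_i^{-1})/(q-q^{-1})$ and $s'_i=(w_i-w_i^{-1})/(q-q^{-1})$. The
rank-one parameters are those of \cite{Koo93}:
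\[
(a_{i1},\dots,a_{i4})=\Bigl(-qx_iw_i,\ -\frac q{x_iw_i},\ \frac{qx_i}{w_i},\
\frac{qw_i}{x_i}\Bigr).
\]
Put $z=e^{\alpha_1}$ and $\theta(x)=\prod_{m\ge0}(1-p^{2m}x)(1-p^{2m+2}/x)$.
Then \eqref{eq:hamiltonian} reads
\begin{equation}\label{eq:vD}
\begin{gathered}
D_s=\mathsf C(z)T_{\alpha_1}+\mathsf C(z^{-1})T_{-\alpha_1}+V(z),\\
\mathsf C(z)=q^{(\rho,\alpha_1)}\,
\frac{\prod_{r=1}^4\theta(a_{1r}^{-1}z^{-1})\,\theta(p\,a_{0r}^{-1}z^{-1})}
{\theta(z^{-2})\,\theta(q^{-2}z^{-2})}.
\end{gathered}
\end{equation}
Here $V$ is the symmetric elliptic function whose simple poles are prescribed
by \eqref{eq:cousin}. This is van Diejen's operator in one variable
\cite{vD94}, in the description by residues used in \cite{Rai20}. By
Theorem~\ref{thm:critical}, it commutes with the radial Casimir operator at the
critical level, and the spherical functions are its eigenfunctions.

The split pair of type $C_n^{(1)}$ gives van Diejen's operator in $n$ variables
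in the same way. For the split pair of type $A_n^{(1)}$ with $n\ge2$, the
$D_\omega$ are the Ruijsenaars operators with step $q^4$ and coupling $q^2$.

Finally, take $\mathfrak g$ of type $F_4^{(1)}$ and $X=\{1,2,3\}$, numbered as
in \cite{Han26}. The two rank-one subdiagrams have types FII and BII. We obtain
\eqref{eq:vD} again, with $\xi_4$ in place of $\alpha_1$, with $p^{1/2}$ in
place of $p$, and with the parameters
\[
(q^{11},-q^7,q^5,-q)\quad\text{and}\quad(q^7,-q^7,q,-q).
\]
Up to a scalar and an additive constant, this operator specializes at $p=0$ to
the radial operator of \cite[Theorem~2.1]{Han26}.

\end{document}
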